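\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Sc}{\mathcal R}
\newcommand{\gE}{g_{\mathrm E}}

\begin{document}
\title[Distributional scalar curvature and the Dini condition]
{Distributional scalar curvature, the Dini condition and the positive mass theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C21; Secondary 53E20, 31B15}
\keywords{Distributional scalar curvature, positive mass theorem, Ricci flow, Fisher information}

\begin{abstract}
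The scalar curvature of a continuous $W^{1,2}$ metric is a well-defined distribution. In this paper, we show that the positive mass theorem fails in this class in every dimension $n\ge3$: there is an asymptotically flat metric on $\R^n$ with zero distributional scalar curvature and negative mass. Moreover, every closed $n$-manifold carries a continuous $W^{1,2}$ metric of positive distributional scalar curvature. We also find the threshold for these phenomena. If the metric is Dini continuous, then Ricci flow recovers its distributional lower bound, and the positive mass inequality and the obstructions to positive scalar curvature hold. Counterexamples exist for every regular modulus of continuity that is not Dini.
\end{abstract}
\maketitle

\section{Introduction}

The positive mass theorem of Schoen and Yau \cite{SY79a} and Witten \cite{Wit81} asserts that a complete asymptotically flat manifold with nonnegative scalar curvature has nonnegative ADM mass. Its counterpart for closed manifolds says that the torus has no metric of positive scalar curvature \cite{SY79b,GL80}. It is natural to ask how much regularity of the metric these theorems need. In this paper, we answer this question, in terms of the modulus of continuity, for metrics whose scalar curvature is a distribution.

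The scalar curvature is a divergence plus a quadratic expression in the first derivatives of the metric. It is therefore defined as a distribution for metrics in $C^0\cap W^{1,2}_{\rm loc}$, as observed by Geroch and Traschen \cite{GT87}. Lee and LeFloch \cite{LL15} formulated nonnegativity of scalar curvature in this sense, and proved the positive mass theorem for spin metrics in $C^0\cap W^{1,n}_{\rm loc}$. Jiang, Sheng and Zhang \cite{JSZ22,JSZ23} treated $W^{1,p}$ metrics with $p>n$ without the spin condition, and showed that Ricci flow preserves distributional lower bounds in that class. Litzinger and Simon \cite{LS25} lowered the exponent in the preservation theorem on closed manifolds to any $p>2$. To our knowledge, the exponent $p=2$, at which the definition is made, has remained open.

A related line of work concerns metrics that are smooth outside a small set, see \cite{Mia02,ST18} for example. Lee and Tam \cite{LT25} proved positive mass and rigidity theorems for continuous metrics whose singular set has codimension greater than two. For bounded discontinuous metrics in high dimensions, Cecchini, Frenck and Zeidler \cite{CFZ} showed that even point singularities can remove obstructions to positive scalar curvature. A different weak notion of lower bound, defined by uniform approximation with smooth metrics, comes from the work of Gromov \cite{Gro14}, Bamler \cite{Bam16} and Burkhardt-Guim \cite{BG19}. Our results also determine when a distributional bound implies a bound in this sense.

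By a \emph{regular modulus} we mean a continuous nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ such that $\omega(0)=0$, $\omega(1)=1$, and $\omega(r)/\sqrt r$ is nonincreasing. It is \emph{Dini} if
\[
 \int_0^1\frac{\omega(r)}r\,dr<+\infty .
\]
For example, a modulus that behaves like $(\log\frac1r)^{-\gamma}$ near zero is Dini exactly when $\gamma>1$. We write $g\in C^{0,\omega}$ if locally, in smooth charts, $|g_{ij}(x)-g_{ij}(y)|\le C\omega(|x-y|)$. Every Dini continuous metric on a closed manifold is in $C^{0,\omega}$ for some regular Dini modulus. Indeed, a bounded Dini modulus $\omega_0$ can be replaced by a multiple of $\int_1^\infty\omega_0(rs)s^{-3/2}ds$.

\begin{theorem}[Negative mass]\label{thm:negative}
Let $n\ge3$, $\varepsilon>0$, and let $\omega$ be a regular modulus that is not Dini. There is a metric $g\in C^{0,\omega}\cap W^{1,2}_{\rm loc}$ on $\R^n$ with $|g-\gE|\le\varepsilon$ and the following properties.
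\begin{enumerate}
\item[(i)] The distributional scalar curvature of $g$ vanishes on $\R^n$.
\item[(ii)] The metric is smooth outside a Cantor set $\Sigma$ of Hausdorff dimension at most $n-2$. If $\omega(r)\log\frac1r\to\infty$ as $r\to0^+$, then $\mathcal H^{n-2}(\Sigma)=0$.
\item[(iii)] Outside a ball, $g=w^{4/(n-2)}\gE$, where $w$ is harmonic and
\[
 w=1+\tfrac m2|x|^{2-n}+O(|x|^{1-n}),\qquad m<0 .
\]
In particular, the ADM mass of $g$ is negative.
\end{enumerate}
\end{theorem}

Thus the positive mass theorem is false for continuous $W^{1,2}$ metrics. It is also false for continuous metrics that are smooth and scalar-flat outside a set of zero $(n-2)$-dimensional measure. Our second theorem shows that the assumption on $\omega$ cannot be weakened.

\begin{theorem}[Recovery of the lower bound]\label{thm:dini}
Let $M$ be a closed manifold, $\kappa\in\R$, and let $g\in W^{1,2}$ be a Dini continuous metric with $\Sc_g\ge\kappa$ in the sense of distributions. Then $g$ is a uniform limit of smooth metrics $g_i$ with
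\[
 \Sc_{g_i}\ge\kappa-1/i .
\]
If $\kappa=0$ and $M$ has no smooth metric of positive scalar curvature, then $(M,d_g)$ is isometric to a smooth Ricci-flat manifold.
\end{theorem}

No integrability of $\partial g$ beyond $L^2$ is assumed. The two theorems lead to the following criteria. We call $(M^n,g)$ \emph{asymptotically flat} if the complement of a compact set is diffeomorphic to the exterior of a ball in $\R^n$, and in these coordinates $g$ is smooth, $g-\gE=O_2(|x|^{-\tau})$ for some $\tau>\frac{n-2}2$, and $\Sc_g$ is integrable.

\begin{corollary}[Positive mass]\label{cor:mass}
Let $n\ge3$ and let $\omega$ be a regular modulus. The following are equivalent.
\begin{enumerate}
\item[(a)] The modulus $\omega$ is Dini.
\item[(b)] Every asymptotically flat $(M^n,g)$ with $g\in C^{0,\omega}\cap W^{1,2}_{\rm loc}$ and $\Sc_g\ge0$ in the sense of distributions has nonnegative mass.
\end{enumerate}
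\end{corollary}

\begin{corollary}[Positive scalar curvature]\label{cor:closed}
Let $M^n$ be closed, $n\ge3$, and let $\omega$ be a regular modulus.
\begin{enumerate}
\item[(a)] If $\omega$ is Dini, then $M$ has a metric in $C^{0,\omega}\cap W^{1,2}$ with $\Sc\ge1$ if and only if it has a smooth one.
\item[(b)] If $\omega$ is not Dini, then $M$ always has a metric in $C^{0,\omega}\cap W^{1,2}$ with $\Sc\ge1$.
\end{enumerate}
\end{corollary}

We do not discuss the equality case in Corollary~\ref{cor:mass}(b).

\medskip
\noindent\textbf{Strategy of the proof.}
We use an idea of Huang and Peng \cite{HP26a}, developed further in \cite{HP26b}. They write the Fisher information of a conjugate heat solution $u$ as a supremum over vector fields $X$, and evolve $X$ by a linear heat equation. The density $\Sc+2\diver X-|X|^2$ is then a supersolution of the heat equation. Their purpose is to prove entropy monotonicity when the flow has no curvature bound at spatial infinity. We apply the same mechanism when the lack of control is at the initial time.

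Mollifications $g_k$ of a $W^{1,2}$ metric with $\Sc_g\ge\kappa$ satisfy only
\[
 \Sc_{g_k}+\diver V_k\ge\kappa-f_k,\qquad \|V_k\|_{L^2}+\|f_k\|_{L^1}\to0 .
\]
We take a large multiple of the error $V_k$ as the initial value of the test field. This removes the divergence at the cost of $\int|V_k|^2u$, with no estimate on the derivatives of $V_k$ or $u$ at time zero. Both remaining errors are controlled by $\sup u$. We then show that $|\Rm|\le C\omega(\sqrt t)/t$ along the flow, so $u$ is bounded if $\omega$ is Dini. Pairing the scalar curvature with conjugate heat solutions is also the approach of \cite{JSZ23}.

This argument singles out the bound for $u$ as the only possible point of failure. It suggests looking for a metric in which negative curvature is concentrated on smaller and smaller sets, while its integral tends to zero through a divergent sequence of small contractions. We realize this with the metric $w^{4/(n-2)}\gE$, where $w$ is harmonic outside a Cantor set and vanishes on it. A vanishing conformal factor is a familiar source of negative mass, see the zero area singularities of Bray and Jauregui \cite{BJ13}. The new point is to choose the Cantor set so thin that $\log w$ changes by only $O(\varepsilon_j)$ at the $j$-th scale, where $\varepsilon_j\to0$ and $\sum\varepsilon_j=\infty$. Nested radial maps, of the kind used for quasiconformal mappings by Gehring and V\"ais\"al\"a \cite{GV73}, then turn the degenerate metric into a continuous and nondegenerate one. In the new coordinates the singular set has zero capacity, so it carries no distributional curvature.

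\medskip
Manifolds are smooth and connected. We write $\gE$ for the Euclidean metric, $\Sc$ for scalar curvature, $a_n:=\frac{4(n-1)}{n-2}$, and $\Box:=\partial_t-\Delta_{g(t)}$. For a ball $B$, the concentric ball with $s$ times the radius is $sB$. Positive constants $c,C$ may change from line to line.

Section~\ref{sec:prelim} contains the definition of distributional scalar curvature and the inequality for test vector fields. Theorem~\ref{thm:dini} is proved in Section~\ref{sec:dini}, and Theorem~\ref{thm:negative} in Section~\ref{sec:example}. The corollaries are derived in Section~\ref{sec:cor}.

\medskip
\noindent\textbf{AI disclosure statement.} This paper was written by an AI system. It has not been refereed.

\section{Distributional scalar curvature and test vector fields}\label{sec:prelim}

\subsection{Distributional scalar curvature}

Fix a smooth background metric $h$. Since the second derivatives of a smooth metric $g$ enter $\Sc_g$ linearly, we can write
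\[
 \Sc_g\,d\mu_g=(\diver_hA_g+B_g)\,d\mu_h .
\]
Here the vector field $A_g$ is linear in $\nabla^hg$, the function $B_g$ is a polynomial of degree two in $\nabla^hg$, and the coefficients are smooth functions of $(x,g)$. For $g\in C^0\cap W^{1,2}_{\rm loc}$ and compactly supported $\varphi\in C^0\cap W^{1,2}$, put
\begin{equation}\label{eq:def}
 \langle\Sc_g,\varphi\rangle:=\int_M\bigl(-d\varphi(A_g)+B_g\varphi\bigr)\,d\mu_h .
\end{equation}
This is the distribution of Lee and LeFloch \cite{LL15}. For a bounded function $P$, we say that $\Sc_g\ge P$ if $\langle\Sc_g,\varphi\rangle\ge\int P\varphi\,d\mu_g$ for all $\varphi\ge0$. By mollification, it suffices to check this for smooth $\varphi$.

If $g_k\to g$ locally uniformly and in $W^{1,2}_{\rm loc}$, then $A_{g_k}\to A_g$ in $L^2_{\rm loc}$ and $B_{g_k}\to B_g$ in $L^1_{\rm loc}$. Hence \eqref{eq:def} does not depend on $h$. For the same reason, the formula for a conformal change extends from the smooth case: if $w\in C^0\cap W^{1,2}_{\rm loc}$ is positive and $\widehat g=w^{4/(n-2)}g$, then
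\begin{equation}\label{eq:conformal}
 \langle\Sc_{\widehat g},\varphi\rangle
 =\langle\Sc_g,w^2\varphi\rangle+a_n\int_M\langle\nabla w,\nabla(w\varphi)\rangle_g\,d\mu_g .
\end{equation}

On a closed manifold, we fix a finite atlas and a subordinate partition of unity $\{\chi_\alpha\}$. The \emph{mollification} of $g$ at scale $\ell$ is the sum of the convolutions of the tensors $\chi_\alpha g$, each taken in its own chart.

\begin{lemma}\label{lem:defect}
Let $M$ be closed, $g\in C^0\cap W^{1,2}$ and $\Sc_g\ge\kappa$. Let $g_k$ be the mollification of $g$ at scale $1/k$. There are smooth vector fields $V_k$ and smooth functions $f_k$ such that
\[
 \Sc_{g_k}+\diver_{g_k}V_k\ge\kappa-f_k,\qquad
 \|V_k\|_{L^2}+\|f_k\|_{L^1}\to0 .
\]
\end{lemma}

\begin{proof}
Put $B':=B_g-\kappa\,d\mu_g/d\mu_h$. By assumption, $\diver_hA_g+B'$ is a nonnegative distribution. So is its product with $\chi_\alpha$, which equals
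\[
 \diver_h(\chi_\alpha A_g)+\chi_\alpha B'-d\chi_\alpha(A_g).
\]
We regard this as a density in the corresponding chart, convolve it with a nonnegative kernel at scale $1/k$, and sum over $\alpha$. Convolution commutes with the coordinate divergence, and $\sum d\chi_\alpha=0$. We obtain smooth $A_k$ and $B_k$ with
\[
 \diver_hA_k+B_k\ge0,\qquad A_k\to A_g\text{ in }L^2,\qquad B_k\to B'\text{ in }L^1 .
\]
Define $V_k$ by $V_k\,d\mu_{g_k}=(A_k-A_{g_k})\,d\mu_h$. Then $V_k\to0$ in $L^2$, and
\begin{align*}
 (\Sc_{g_k}+\diver_{g_k}V_k-\kappa)\,d\mu_{g_k}
 &=(\diver_hA_k+B_{g_k})\,d\mu_h-\kappa\,d\mu_{g_k}\\
 &\ge(B_{g_k}-B_k)\,d\mu_h-\kappa\,d\mu_{g_k}.
\end{align*}
The last expression tends to zero in $L^1$. We call it $-f_k\,d\mu_{g_k}$.
\end{proof}

\subsection{Test vector fields}

Let $g(t)$, $t\in[0,T]$, be a smooth Ricci flow on a closed manifold. Given a smooth $\phi$ with $\int\phi^2d\mu_{g(T)}=1$, let $u\ge0$ solve
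\[
 \partial_tu=-\Delta u+\Sc u,\qquad u(T)=\phi^2 .
\]
Then $\frac d{dt}\int vu\,d\mu=\int(\Box v)u\,d\mu$ for every smooth $v$. In particular $\int u\,d\mu=1$. By the maximum principle,
\begin{equation}\label{eq:usup}
 u\le\sup_M\phi^2\cdot\exp\int_0^T\sup_M|\Sc_{g(t)}|\,dt .
\end{equation}

The next inequality interpolates between the monotonicity of $\int\Sc u$ and the test field inequality of \cite[Section~2.3]{HP26a}. The latter is a dual form of Perelman's $\mathcal F$-monotonicity \cite{Per02}.

\begin{proposition}\label{prop:test}
For every smooth vector field $V$ and every $\beta\in(0,1]$,
\[
 \int_M\Bigl(\Sc+\diver V-\frac{|V|^2}{4\beta}\Bigr)u\,d\mu\,\Big|_{t=0}
 \le\int_M\bigl(\Sc\phi^2+4\beta|\nabla\phi|^2\bigr)\,d\mu_{g(T)} .
\]
\end{proposition}

\begin{proof}
Solve $\partial_tX=\Delta X+\Ric(X)$ with $X(0)=V/(2\beta)$. This is the Hodge heat equation for the dual one-form, see \cite{IK03}. By \cite[Lemma~2.6]{HP26a},
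\[
 \Box|X|^2=-2|\nabla X|^2,\qquad \Box\diver X=2\langle\Ric,\nabla X\rangle .
\]
Since $\Box\Sc=2|\Ric|^2$, the function $Q:=\Sc+\beta(2\diver X-|X|^2)$ satisfies
\[
 \Box Q=2(1-\beta)|\Ric|^2+2\beta|\Ric+\nabla X|^2\ge0 .
\]
Hence $\int Qu\,d\mu$ is nondecreasing. Its value at $t=0$ is the left side of the desired inequality. At $t=T$ we use
\[
 \int_M(2\diver X-|X|^2)\phi^2\,d\mu
 =\int_M\bigl(4|\nabla\phi|^2-|\phi X+2\nabla\phi|^2\bigr)\,d\mu .\qedhere
\]
\end{proof}

\section{Ricci flow under the Dini condition}\label{sec:dini}

\subsection{A curvature estimate}

We use the following theorem of Simon \cite[Theorem~1.1]{Sim02}. Suppose that $|\nabla^i\Rm|_{\widehat g}\le K_i$ for all $i\ge0$, and that $|g_0-\widehat g|_{\widehat g}$ is less than a dimensional constant. Then the Ricci--DeTurck flow $\widetilde g(t)$ from $g_0$ with background $\widehat g$ exists on $[0,t_0]$, where $t_0=t_0(n,K_0)>0$. It remains uniformly equivalent to $\widehat g$, and $|\widehat\nabla^i\widetilde g|\le C(n,K_0,\dots,K_i)\,t^{-i/2}$.

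\begin{lemma}\label{lem:curvature}
Let $(M,h)$ be closed and let $\omega$ be a regular modulus. Let $g_0$ be a smooth metric with $C_0^{-1}h\le g_0\le C_0h$, whose components have modulus of continuity $C_0\omega$ in the fixed atlas. There are $T,C>0$, depending only on $h$, the atlas, the partition of unity, $C_0$ and $\omega$, such that the Ricci flow from $g_0$ exists on $[0,T]$ and
\[
 |\Rm|_{g(t)}\le\frac{C\omega(\sqrt t)}t\qquad\text{for }0<t\le T .
\]
\end{lemma}

\begin{proof}
Let $\widehat g$ be the mollification of $g_0$ at a small scale $\ell$, and put $\delta:=\omega(\ell)\ge\ell$. Then
\[
 |\widehat g-g_0|\le C\delta,\qquad |\partial^i\widehat g|\le C_i\delta\ell^{-i}\quad(i\ge1).
\]
We multiply both metrics by $\ell^{-2}$ and dilate the charts accordingly. The components of $\widehat g$ are now bounded with all derivatives, and $|\nabla^i\Rm|_{\widehat g}\le C_i\delta$. If $\ell\le\ell_0$, with $\ell_0$ uniform, Simon's theorem applies with a uniform $t_0\le1$.

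The tensor $k:=\widetilde g-\widehat g$ satisfies
\begin{equation}\label{eq:deturck}
 \partial_tk=\widetilde g^{ab}\widehat\nabla_a\widehat\nabla_bk
 +\widetilde g^{-1}*\widetilde g^{-1}*\widehat\nabla k*\widehat\nabla k
 +\widetilde g^{-1}*\widetilde g*\Rm_{\widehat g}.
\end{equation}
As long as $|k|$ is less than a small dimensional constant, it follows that
\[
 (\partial_t-\widetilde g^{ab}\widehat\nabla_a\widehat\nabla_b)|k|^2
 \le-|\widehat\nabla k|^2+C\delta|k| .
\]
After decreasing $\ell_0$, the maximum principle and continuity give $|k|\le C\delta$ on $[0,t_0]$.

On $[t_0/2,t_0]$, all derivatives of $\widetilde g$ are uniformly bounded. There we regard \eqref{eq:deturck} as a linear parabolic system for $k$, treating one factor $\widehat\nabla k$ as a coefficient. Its coefficients are bounded with their derivatives, and its inhomogeneous term is $O(\delta)$ in $C^1$. The interior Schauder estimate gives $|\widehat\nabla k|+|\widehat\nabla^2k|\le C\delta$ at time $t_0$. Therefore $|\Rm|_{\widetilde g(t_0)}\le C\delta$.

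The flow $\widetilde g$ differs from the Ricci flow by diffeomorphisms. Scaling back, the Ricci flow from $g_0$ exists up to time $t_0\ell^2$, and its curvature at that time is at most $C\omega(\ell)\ell^{-2}$. Since $\ell\le\ell_0$ is arbitrary and $\omega(\ell)\le t_0^{-1/4}\omega(\sqrt{t_0}\,\ell)$, the lemma follows.
\end{proof}

\subsection{Recovery of the lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:dini}]
Choose a regular Dini modulus $\omega$ with $g\in C^{0,\omega}$. Let $g_k,V_k,f_k$ be given by Lemma~\ref{lem:defect}. For large $k$, the metrics $g_k$ satisfy the hypotheses of Lemma~\ref{lem:curvature} with the same $C_0$. Let $g_k(t)$, $t\in[0,T]$, be their Ricci flows. By the Dini condition,
\[
 E(t):=\int_0^t\frac{\omega(\sqrt s)}s\,ds
\]
is finite and tends to zero as $t\to0^+$. Integrating the flow equation, we obtain
\begin{equation}\label{eq:equivalent}
 e^{-CE(t)}g_k\le g_k(t)\le e^{CE(t)}g_k .
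\end{equation}

We claim that, for each fixed $t\in(0,T]$,
\begin{equation}\label{eq:claim}
 \liminf_{k\to\infty}\,\min_M\Sc_{g_k(t)}\ge\kappa .
\end{equation}
Let $x_k$ be a minimum point of $\Sc_{g_k(t)}$. By Shi's derivative estimates and \eqref{eq:equivalent}, these functions are Lipschitz with respect to $h$, with a constant $L$ independent of $k$. Fix a small $r>0$. Choose $\phi_k$ supported in $B_h(x_k,r)$ with
\[
 \int_M\phi_k^2\,d\mu_{g_k(t)}=1,\qquad
 \sup_M\phi_k^2+\int_M|\nabla\phi_k|^2\,d\mu_{g_k(t)}\le C_r .
\]
Let $u_k$ be the conjugate heat solution with $u_k(t)=\phi_k^2$. By \eqref{eq:usup} and Lemma~\ref{lem:curvature}, we have $u_k\le U:=C_re^{CE(T)}$. We apply Proposition~\ref{prop:test} on $[0,t]$ with $V=V_k$ and obtain
\[
 \kappa-U\int_M\Bigl(|f_k|+\frac{|V_k|^2}{4\beta}\Bigr)d\mu_{g_k}
 \le\min_M\Sc_{g_k(t)}+Lr+4\beta C_r .
\]
Letting first $k\to\infty$, then $\beta\to0^+$, and finally $r\to0^+$, we get \eqref{eq:claim}.

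Now take $t_i\to0^+$, and then $k_i\ge i$ so large that $\Sc_{g_{k_i}(t_i)}\ge\kappa-1/i$. By \eqref{eq:equivalent}, the metrics $g_{k_i}(t_i)$ converge uniformly to $g$. This proves the first assertion.

For the second, note that \eqref{eq:equivalent} gives uniform volume and diameter bounds. By Lemma~\ref{lem:curvature}, \cite{CGT82} and Hamilton's compactness theorem \cite{Ham95}, a subsequence of the flows converges, modulo diffeomorphisms, to a smooth Ricci flow $g_\infty(t)$ on $M$ for $t\in(0,T)$. By \eqref{eq:claim}, its scalar curvature is nonnegative. If its Ricci tensor were nonzero somewhere, the strong maximum principle would give positive scalar curvature at later times. Hence $g_\infty$ is Ricci-flat and independent of $t$. By \eqref{eq:equivalent}, the Gromov--Hausdorff distance between $(M,d_{g_\infty})$ and $(M,d_g)$ is at most $CE(t)$ for every $t>0$. The two spaces are therefore isometric.
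\end{proof}

\section{A scalar-flat metric of negative mass}\label{sec:example}

Throughout this section, $n\ge3$ and $\omega$ is a regular modulus that is not Dini. The construction depends on a parameter $\eta\in(0,\frac12]$, which is taken small in terms of $n$ and $\varepsilon$. The constants $c,C$ depend only on $n$, and $a\asymp b$ means $cb\le a\le Cb$.

\subsection{The Cantor set}

For a large integer $N$, choose $z_1,\dots,z_N\in B(0,\frac12)$ with mutual distances at least $2d$, where $d=cN^{-1/n}\le\frac14$. Put
\[
 \lambda_-:=N^{-1/(n-2)},\qquad\lambda_+:=(2/N)^{1/(n-1)} .
\]
We fix $N=N(n)$ so large that $\lambda_+\le\min\{d/10,\,4^{-4}\}$.

The function $G(r):=r^{n-2}\omega(r^{3/2})$ is continuous and strictly increasing, and
\[
 \lambda^{n-1}G(r)\le G(\lambda r)\le\lambda^{n-2}G(r)\qquad\text{for }0<\lambda\le1 .
\]
Starting from $r_0=t_0=1$, define
\[
 \varepsilon_j:=\eta\,\omega(r_j^{3/2}),\qquad
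 t_{j+1}:=(1-\varepsilon_j)t_j,\qquad
 G(r_{j+1})=\frac{G(r_j)}{N(1-\varepsilon_j)} .
\]
Then
\begin{equation}\label{eq:ratios}
 \lambda_-\le\frac{r_{j+1}}{r_j}\le\lambda_+,\qquad
 \Bigl(\frac{r_{j+1}}{r_j}\Bigr)^{3/4}\le\frac{\varepsilon_{j+1}}{\varepsilon_j}\le1 .
\end{equation}
In particular $\varepsilon_j\to0$. Since $r_j\ge\lambda_-^j$ and $\omega$ is not Dini, we have $\sum\varepsilon_j=\infty$, and hence $t_j\to0$. By induction $N^j\varepsilon_jr_j^{n-2}t_j=\eta$. It follows that
\begin{equation}\label{eq:telescope}
 \sum_{i\ge j}N^{-i}r_i^{2-n}=\frac1\eta\sum_{i\ge j}(t_i-t_{i+1})=\frac{t_j}\eta
 =\frac{N^{-j}r_j^{2-n}}{\varepsilon_j}.
\end{equation}

Let $I$ range over the finite words in $\{1,\dots,N\}$, and always write $j=|I|$ for the length. Define
\[
 x_\emptyset:=0,\qquad x_{Ii}:=x_I+r_jz_i,\qquad B_I:=B(x_I,r_j).
\]
The balls $10B_{Ii}$, $1\le i\le N$, are disjoint and lie in $\frac34B_I$. Put
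\[
 K_j:=\bigcup_{|I|=j}\overline B_I,\qquad K:=\bigcap_jK_j,\qquad K_I:=K\cap B_I .
\]
Then $K$ is a Cantor set and $K\cap10B_I=K_I\subset\frac34B_I$. Let $\mu_I$ be the probability measure on $K_I$ that gives equal mass to all subcells of the same level, and set
\[
 p_I(x):=\varepsilon_jr_j^{n-2}\int|x-y|^{2-n}\,d\mu_I(y),\qquad
 q_I:=p_I-7^{2-n}\varepsilon_j .
\]
These functions are lower semicontinuous on $\R^n$ and harmonic outside $K_I$.

\begin{lemma}\label{lem:barrier}
The following estimates hold.
\begin{enumerate}
\item[(i)] $p_I\le C$ on $\R^n$, and $p_I\ge c$ on $K_I$.
\item[(ii)] $p_I\le C\varepsilon_j$ outside $\bigcup_iB_{Ii}$.
\item[(iii)] $q_I\le0$ on $\partial(8B_I)$, and $q_I\ge c\varepsilon_j$ on $\overline B_I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in K_I$ and $i\ge j$. The points $y$ that lie in the same cell of level $i$ as $x$, but not in the same cell of level $i+1$, have total mass $(1-1/N)N^{j-i}$. They satisfy $dr_i\le|x-y|\le2r_i$. By \eqref{eq:telescope},
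\[
 p_I(x)\asymp\varepsilon_jr_j^{n-2}N^j\sum_{i\ge j}N^{-i}r_i^{2-n}=1 .
\]
For general $x$, let $x'$ be a nearest point of $K_I$. Then $|x'-y|\le2|x-y|$ for all $y\in K_I$, which gives the upper bound in (i).

Outside the balls $B_{Ii}$, the distance to $K_I$ is at least $r_{j+1}/4\ge cr_j$. This gives (ii). For (iii), we use $|x-y|\ge7r_j$ when $x\in\partial(8B_I)$, and $|x-y|\le2r_j$ when $x\in\overline B_I$.
\end{proof}

\subsection{The conformal factor}

Let $w_k$ be the harmonic function on $\R^n\setminus K_k$ that vanishes on $\partial K_k$ and tends to $1$ at infinity. The sequence $w_k$ is increasing, and its Dirichlet energies, which are the capacities of the sets $K_k$, are decreasing. The limit $w$ is harmonic on $\R^n\setminus K$, tends to $1$ at infinity, and satisfies
\begin{equation}\label{eq:energy}
 0<w\le1,\qquad\int_{\R^n\setminus K}|\nabla w|^2\,dx<+\infty .
\end{equation}
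Let $w_I$ denote the mean of $w$ over $\partial(8B_I)$, and put
\[
 U_I:=\overline{3B_I}\setminus\bigcup_i3B_{Ii} .
\]
The sets $U_I$ cover $\overline{3B_\emptyset}\setminus K$.

\begin{lemma}\label{lem:w}
If $\eta$ is small, the following statements hold.
\begin{enumerate}
\item[(i)] $w\le W_j:=\prod_{i<j}(1-c\varepsilon_i)$ on $8B_I\setminus K$. In particular, $w$ extends continuously by zero to $K$.
\item[(ii)] $|w-1|\le C\eta$ outside $B_\emptyset$. Moreover, $|w_{Ii}-w_I|\le C\varepsilon_jw_I$, and
\[
 |w-w_I|+r_j|\nabla w|\le C\varepsilon_jw_I\qquad\text{on }U_I .
\]
\item[(iii)] $\displaystyle\sum_{|I|=j}w_I^2r_j^{n-2}\le CW_j/\varepsilon_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $m_I$ be the supremum of $w$ on $8B_I\setminus K$, and let $k>j$. The harmonic function $m_I-w_k$ is nonnegative on $\partial(8B_I)$ and equals $m_I$ on $\partial K_k$. By Lemma~\ref{lem:barrier} and the maximum principle,
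\[
 m_I-w_k\ge c\,m_Iq_I\qquad\text{on }8B_I\setminus K_k .
\]
Letting $k\to\infty$, we obtain $w\le(1-c\varepsilon_j)m_I$ on $B_I\setminus K$. Since $8B_{Ii}\subset B_I$, this gives $m_{Ii}\le(1-c\varepsilon_j)m_I$. Finally, $W_j\to0$ because $\sum\varepsilon_j=\infty$.

(ii) The maximum principle on $\R^n\setminus K$ gives $1-w\le Cp_\emptyset$. This proves the first assertion.

Let $v_I$ be the harmonic function on $8B_I$ with boundary values $w$, so that $v_I(x_I)=w_I$. By Harnack's inequality on the annulus $10B_I\setminus\overline B_I$, we have $w\asymp w_I$ on $\partial(8B_I)$. Hence $v_I\asymp w_I$ on $8B_I$. The function $v_I-w$ is therefore zero on $\partial(8B_I)$, comparable to $w_I$ on $K_I$, and harmonic in between. It is nonnegative, and Lemma~\ref{lem:barrier} gives
\begin{equation}\label{eq:compare}
 c\,w_Iq_I\le v_I-w\le Cw_Ip_I\qquad\text{on }8B_I\setminus K_I .
\end{equation}

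We claim that
\begin{equation}\label{eq:b}
 b_I:=\frac{r_j}{w_I}\sup_{4B_I}|\nabla v_I|\le L\varepsilon_j
\end{equation}
for a constant $L=L(n)$. For $I=\emptyset$, this follows from $|v_\emptyset-1|\le C\eta$ and $\varepsilon_0=\eta$. Assume \eqref{eq:b} for $I$, and let $J=Ii$ and $\lambda=r_{j+1}/r_j$. By \eqref{eq:compare} and Lemma~\ref{lem:barrier}(ii),
\[
 |v_I-v_J|\le C_1\varepsilon_jw_I
\]
on $\partial(8B_J)$, and hence on $8B_J$. Evaluating at $x_J$ and using the interior gradient estimate, we get
\begin{equation}\label{eq:step}
 |w_J-w_I|\le(b_I+C_1\varepsilon_j)w_I,\qquad
 b_J\le\frac{w_I}{w_J}\,(\lambda b_I+C_2\varepsilon_j),
\end{equation}
where $C_1,C_2$ depend only on $n$. If $(L+C_1)\eta\le\frac12$, then $w_I/w_J\le2$. By \eqref{eq:ratios},
\[
 b_J\le2\bigl(\lambda_+^{1/4}L+C_2\lambda_-^{-3/4}\bigr)\varepsilon_{j+1}.
\]
Since $\lambda_+^{1/4}\le\frac14$, the induction closes if we first choose $L\ge4C_2\lambda_-^{-3/4}$ and then choose $\eta$ small.

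The bound for $w_{Ii}-w_I$ now follows from \eqref{eq:step}. By \eqref{eq:compare}, \eqref{eq:b} and Lemma~\ref{lem:barrier}(ii), we have $|w-w_I|\le C\varepsilon_jw_I$ on $4B_I\setminus\bigcup_iB_{Ii}$. This set contains the $r_{j+1}$-neighborhood of $U_I$, so the interior gradient estimate completes the proof of (ii).

(iii) Let $\Theta_I$ be the outward flux of $\nabla w$ through $\partial(2B_I)$. By the divergence theorem, $\sum_{|I|=j}\Theta_I=\Theta_\emptyset\le C$. For $r_j\le s\le8r_j$, the mean of $w$ over $\partial B(x_I,s)$ equals a constant minus $\Theta_Is^{2-n}/((n-2)|S^{n-1}|)$. The mean of $v_I$ over each of these spheres is $w_I$. Averaging the lower bound in \eqref{eq:compare} over $\partial B_I$, we find
\[
 c\,\varepsilon_jw_I\le\Theta_Ir_j^{2-n}.
\]
We multiply by $w_Ir_j^{n-2}$, use $w_I\le W_j$, and sum over $I$.
\end{proof}

\subsection{A change of coordinates}

The metric $w^{4/(n-2)}\gE$ is scalar-flat outside $K$ and degenerates on $K$. We now remove the degeneration by a homeomorphism. Put
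\[
 \sigma_I:=w_I^{2/(n-2)},\qquad\rho_I:=\sigma_Ir_j,\qquad s_I:=\sigma_I/\sigma_{I^-}.
\]
Here $I^-$ is $I$ with its last letter deleted, and $\sigma_{\emptyset^-}:=1$. By Lemma~\ref{lem:w}(ii) and \eqref{eq:ratios}, we have $|s_I-1|\le C\varepsilon_j$.

Fix a smooth function $\chi$ that equals $1$ on $[0,2]$ and vanishes on $[\frac52,\infty)$. For small $\eta$, the map
\[
 \psi_I(x):=x+(s_I-1)\,\chi\Bigl(\frac{|x-x_I|}{r_j}\Bigr)(x-x_I)
\]
is a diffeomorphism of $\R^n$. It is the identity outside $\frac52B_I$ and a homothety of ratio $s_I$ on $2B_I$. Let $\Psi_j$ be the composition of the maps $\psi_I$ with $|I|=j$, whose supports are disjoint. Define $\Phi_{-1}:=\mathrm{id}$ and $\Phi_j:=\Phi_{j-1}\circ\Psi_j$. By induction, $\Phi_{j-1}$ is a homothety of ratio $\sigma_{I^-}$ on $10B_I$, and $\Phi_j$ is a homothety of ratio $\sigma_I$ on $2B_I$.

For every $k\ge j-1$, the map $\Phi_k$ agrees with $\Phi_{j-1}$ outside $\bigcup_{|I|=j}3B_I$. It sends $\overline{3B_I}$ onto one and the same closed ball $D_I$, of radius $3\sigma_{I^-}r_j\le3r_j$. The balls $D_I$ of a given level are disjoint. Hence $\Phi_k$ converges uniformly to a homeomorphism $\Phi$ of $\R^n$. It is the identity outside $3B_\emptyset$, and it is a diffeomorphism from $\R^n\setminus K$ onto the complement of the Cantor set
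\[
 \Sigma:=\Phi(K)=\bigcap_j\bigcup_{|I|=j}D_I .
\]
We define
\[
 g:=\Phi_*\bigl(w^{4/(n-2)}\gE\bigr)\quad\text{on }\R^n\setminus\Sigma,\qquad
 g:=\gE\quad\text{on }\Sigma .
\]

\begin{lemma}\label{lem:g}
If $\eta$ is small, then $\rho_I\ge c\,r_j^{3/2}$, and on $\Phi(U_I)$ we have
\[
 |g-\gE|+\rho_I|\partial g|\le C\varepsilon_j,\qquad\dist(\cdot,\Sigma)\asymp\rho_I .
\]
\end{lemma}

\begin{proof}
We have $\sigma_I\ge(1-C\eta)^{j+1}$ and $r_j\le\lambda_+^j$. The first assertion follows once $1-C\eta\ge\lambda_+^{1/2}$.

Near $U_I$ we have $\Phi=\Phi_{j-1}\circ\psi_I$. Therefore
\[
 |\sigma_I^{-1}D\Phi-\mathrm{Id}|+r_j\sigma_I^{-1}|D^2\Phi|\le C\varepsilon_j\qquad\text{on }U_I .
\]
By Lemma~\ref{lem:w}(ii), the function $\sigma_I^{-1}w^{2/(n-2)}$ is within $C\varepsilon_j$ of $1$ on $U_I$, and its gradient is at most $C\varepsilon_j/r_j$. As a matrix,
\[
 g\circ\Phi=w^{4/(n-2)}(D\Phi)^{-T}(D\Phi)^{-1}.
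\]
The factors $\sigma_I$ cancel in this expression, and the chain rule gives the estimate for $g$.

The set $\Phi(U_I)$ lies in $D_I$, which meets $\Sigma$ and has radius comparable to $\rho_I$. This gives the upper bound for the distance. For the lower bound, note that $\Phi(10B_I)$ is the ball $\frac{10}3D_I$, up to its boundary. The points of $\Sigma$ in this ball lie in the sets $\Phi(B_{Ii})$. Each of these is a ball concentric with $D_{Ii}$ and contained in $\frac12D_{Ii}$. Since $\Phi(U_I)$ avoids the interiors of the $D_{Ii}$, whose radii are at least $c\rho_I$, the lower bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:negative}]
Outside $3B_\emptyset$ we have $g=w^{4/(n-2)}\gE$. There $1-w$ is a positive harmonic function tending to zero at infinity. Its expansion begins with a positive multiple of $|x|^{2-n}$, which proves (iii). By Lemmas~\ref{lem:w} and \ref{lem:g}, we have $|g-\gE|\le C\eta\le\varepsilon$ on $\R^n$.

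We next check the modulus of continuity. Write $\mathsf d:=\dist(\cdot,\Sigma)$. On $\Phi(U_I)$, Lemma~\ref{lem:g} gives $\varepsilon_j=\eta\,\omega(r_j^{3/2})\le C\omega(\mathsf d)$. Together with the estimates for $w$ outside $3B_\emptyset$, this yields
\[
 |g-\gE|+\mathsf d\,|\partial g|\le C\omega(\mathsf d)\qquad\text{on }\R^n\setminus\Sigma .
\]
If $|y-y'|\ge\mathsf d(y)/2$, then $\mathsf d(y)$ and $\mathsf d(y')$ are at most $3|y-y'|$. Thus $|g(y)-g(y')|\le C\omega(|y-y'|)$. If $|y-y'|<\mathsf d(y)/2$, the same bound follows by integrating $\partial g$ along the segment, because $\omega(r)/r$ is nonincreasing. Hence $g\in C^{0,\omega}$.

By Lemma~\ref{lem:w}(iii),
\begin{equation}\label{eq:content}
 \sum_{|I|=j}\rho_I^{n-2}\le\frac{CW_j}{\varepsilon_j}.
\end{equation}
The balls $D_I$ with $|I|=j$ cover $\Sigma$, and their radii are at most $C\rho_I\le Cr_j$. For each $\gamma>0$ we have $\liminf r_j^\gamma/\varepsilon_j=0$, since $\sum r_j^\gamma<\infty=\sum\varepsilon_j$. Thus $\mathcal H^{n-2+\gamma}(\Sigma)=0$. If $\omega(r)\log\frac1r\to\infty$, then $j\varepsilon_j\to\infty$. In that case $W_j=O(j^{-2})$, so the right side of \eqref{eq:content} tends to zero. This proves (ii).

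By Lemma~\ref{lem:g} and \eqref{eq:content},
\[
 \int_{D_\emptyset\setminus\Sigma}|\partial g|^2\,dy
 \le C\sum_j\varepsilon_j^2\sum_{|I|=j}\rho_I^{n-2}
 \le C\sum_j\varepsilon_jW_j
 \le C\sum_j(W_j-W_{j+1})\le C .
\]
Since $\mathcal H^{n-1}(\Sigma)=0$, almost every line parallel to a coordinate axis misses $\Sigma$. It follows that $g\in W^{1,2}_{\rm loc}(\R^n)$.

It remains to prove (i). Let $\zeta:\R\to[0,1]$ be smooth, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. Put
\[
 \zeta_k:=\zeta(k\,w\circ\Phi^{-1}).
\]
By Lemma~\ref{lem:w}(i), this function is smooth and vanishes near $\Sigma$. It tends to $1$ at every point outside $\Sigma$. By conformal change and \eqref{eq:energy},
\[
 \int|\nabla\zeta_k|_g^2\,d\mu_g
 =\int k^2\zeta'(kw)^2\,w^2|\nabla w|^2\,dx
 \le C\int_{\{0<w\le2/k\}}|\nabla w|^2\,dx\to0 .
\]
Let $\varphi\in C_c^\infty(\R^n)$. The metric $g$ is smooth and scalar-flat near the support of $\zeta_k\varphi$, so $\langle\Sc_g,\zeta_k\varphi\rangle=0$. The functions $\zeta_k\varphi$ are uniformly bounded and converge to $\varphi$ almost everywhere and in $W^{1,2}$. Since $A_g\in L^2_{\rm loc}$ and $B_g\in L^1_{\rm loc}$, we can pass to the limit in \eqref{eq:def}. Therefore $\langle\Sc_g,\varphi\rangle=0$.
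\end{proof}

\section{Positive mass and positive scalar curvature}\label{sec:cor}

Both corollaries use the following observation of Lohkamp \cite{Loh99}. Suppose that an end has the metric $w^{4/(n-2)}\gE$, where $w$ is harmonic, $w\to1$ at infinity, and the mass is negative. Then $w<1$ on and outside a large sphere $S$. Choose $\max_Sw<s_0<s_1<1$. Let $F$ be smooth and concave, with $F(s)=s$ for $s\le s_0$, $F''<0$ on $(s_0,s_1)$, and $F$ constant for $s\ge s_1$. We replace $w$ by $F(w)$ outside $S$. Since $\Delta F(w)=F''(w)|\nabla w|^2$, the new metric has nonnegative scalar curvature there, and positive scalar curvature on some open set. Outside a compact set it is a constant multiple of $\gE$. We call this operation \emph{flattening the end}.

\begin{proof}[Proof of Corollary~\ref{cor:mass}]
Theorem~\ref{thm:negative} shows that (b) implies (a). Conversely, let $\omega$ be Dini and suppose that $g$ has mass $m<0$.

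We first make the end conformally flat, following Schoen and Yau \cite{SY81}. Let $\chi_s$ be a cutoff that equals $1$ inside the coordinate sphere of radius $s$ and vanishes outside the sphere of radius $2s$, with $|\partial^i\chi_s|\le Cs^{-i}$. Put
\[
 g_s:=\chi_sg+(1-\chi_s)\gE,\qquad P_s:=\Sc_{g_s}-\chi_s\Sc_g .
\]
The function $P_s$ is smooth, is supported in the annulus $\{s\le|x|\le2s\}$, and is $O(s^{-\tau-2})$. Since $\tau>\frac{n-2}2$, it tends to zero in $L^{n/2}$ and in $L^{2n/(n+2)}$. The metrics $g_s$ satisfy a uniform Sobolev inequality. Hence, for large $s$, there is a positive weak solution $w$ of
\[
 -a_n\Delta_{g_s}w+P_sw=0,\qquad w\to1\text{ at infinity},
\]
and $\|w-1\|_{L^{2n/(n-2)}}\to0$ as $s\to\infty$. The function $w$ belongs to $W^{1,2}_{\rm loc}$, is smooth on the end, and is H\"older continuous by the De Giorgi--Nash theorem.

Write $w=1+\frac12m_s|x|^{2-n}+O(|x|^{1-n})$. Integrating the equation, we get
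\[
 -2(n-1)|S^{n-1}|\,m_s=\int P_sw\,d\mu_{g_s}
 =\int_{\{s\le|x|\le2s\}}\Sc_{g_s}\,d\mu_{g_s}+o(1).
\]
The last integral equals the difference of the ADM flux integrals of $g_s$ over the two boundary spheres, up to $O(s^{n-2-2\tau})$. The outer flux is zero and the inner one tends to $2(n-1)|S^{n-1}|\,m$. Thus $m_s\to m$.

Fix $s$ with $m_s<0$. By \eqref{eq:conformal}, the metric $w^{4/(n-2)}g_s$ has nonnegative distributional scalar curvature. We flatten its end and identify the opposite faces of a large coordinate cube. This gives a Dini continuous $W^{1,2}$ metric with $\Sc\ge0$ on $T^n\#\widehat M$, where $\widehat M$ is the one-point compactification of $M$. The metric is smooth and has positive scalar curvature on some open set.

The manifold $T^n\#\widehat M$ has no smooth metric of positive scalar curvature. This is \cite{SY79b} for $n\le7$, \cite{GL80} in the spin case, and \cite{SY22} in general. By Theorem~\ref{thm:dini}, our metric is isometric to a smooth Ricci-flat one. A distance-preserving map between smooth Riemannian manifolds is smooth, so this contradicts the positivity on an open set.
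\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
Part (a) follows from Theorem~\ref{thm:dini} and scaling.

For (b), we flatten the end of the metric in Theorem~\ref{thm:negative}, multiply by a constant and dilate. We obtain a metric $g_*\in C^{0,\omega}\cap W^{1,2}_{\rm loc}$ on $\R^n$ that equals $\gE$ outside $B(0,\frac12)$ and satisfies $\Sc_{g_*}\ge c\theta$. Here $\theta\ge0$ is smooth, is supported in $B(0,1)$, and equals $1$ on a small ball $B_*$. We spread many copies of $g_*$ over $M$, as in the crushed ice problem \cite{RT75}. Constants below do not depend on the parameter $s$.

Fix a smooth metric $g_0$ on $M$ and a maximal $4s$-separated set $\{p_i\}$. In normal coordinates at $p_i$ we have $g_0-\gE=O(|x|^2)$. A cutoff on $B(p_i,2s)$ therefore changes $g_0$ into a metric that equals $\gE$ on $B(p_i,s)$, with bounded $C^2$ norm. On $B(p_i,s)$ we then replace $\gE$ by the metric with components $(g_*)_{ab}(x/s)$. The resulting metric $g_s$ is uniformly equivalent to $g_0$, and
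\[
 \Sc_{g_s}\ge P:=-C+cs^{-2}\sum_i\theta_i ,
\]
where $\theta_i(x):=\theta(x/s)$ in the chart at $p_i$.

The balls $B(p_i,5s)$ cover $M$ with bounded overlap, and $\theta_i=1$ on a fixed fraction of the $i$-th ball. The Poincar\'e inequality on these balls gives
\[
 \int_M\varphi^2\le C\int_M\Bigl(s^2|\nabla\varphi|^2+\sum_i\theta_i\varphi^2\Bigr)
 \qquad\text{for all }\varphi\in W^{1,2}(M).
\]
Hence the first eigenvalue $\Lambda$ of $-a_n\Delta_{g_s}+P$ is positive for small $s$. Let $w>0$ be a first eigenfunction. It belongs to $W^{1,2}$. Since the coefficients of the operator are continuous, it also belongs to $C^{0,1/2}\subset C^{0,\omega}$. By \eqref{eq:conformal}, the metric $\widehat g:=w^{4/(n-2)}g_s$ satisfies
\[
 \langle\Sc_{\widehat g},\varphi\rangle
 \ge\int_M\bigl(Pw^2\varphi+a_n\langle\nabla w,\nabla(w\varphi)\rangle\bigr)\,d\mu_{g_s}
 =\Lambda\int_Mw^{-4/(n-2)}\varphi\,d\mu_{\widehat g}
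\]
for every $\varphi\ge0$. A constant multiple of $\widehat g$ therefore has $\Sc\ge1$.
\end{proof}

\end{document}
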